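\documentclass[12pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Mscr{\mathscr{M}}
\newcommand\Nscr{\mathscr{N}}
\newcommand\BM{\mathrm{B}|\mathscr{M}|}

\begin{document}

\title{Analytic cycles on Stein manifolds\\ and complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an integral cohomology class of a Stein manifold $X$ is the class of an analytic cycle if and only if it comes from the complex cobordism of $X$. In fact, every element of $MU^{2q}(X)$, $q\ge 1$, is represented by a finite holomorphic map from a Stein manifold. We also characterise the classes of closed complex submanifolds of $X$. The main step is a parametric h-principle for holomorphic germs along moving finite sets.
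\end{abstract}

\maketitle

\section{The main result}

Throughout, $X$ is a connected Stein manifold of complex dimension $n$, and $q\ge 1$ is an integer. An \emph{analytic cycle} of codimension $q$ in $X$ is a locally finite sum $V=\sum n_iV_i$, where $n_i\in\Z$ and the $V_i$ are irreducible closed complex subvarieties of codimension $q$. It has a fundamental class $[V]\in H^{2q}(X,\Z)$, and classes of this form are called \emph{analytic}. Our purpose is to decide which classes are analytic. This is the Stein counterpart of the integral Hodge problem.

We first recall the necessary conditions. A proper holomorphic map $g:W\to X$ from a complex manifold of pure dimension $n-q$ defines an element $[g]$ of the complex cobordism group $MU^{2q}(X)$; see Quillen \cite{Quillen}. The Thom homomorphism
\[
 \mu:MU^{2q}(X)\longrightarrow H^{2q}(X,\Z)
\]
takes $[g]$ to the class of the cycle $g_*W$. By resolving the singularities of the $V_i$, and treating the positive and the negative part of $V$ separately, one sees that every analytic class lies in the image of $\mu$ (cf.\ Totaro \cite{Totaro}). The class of a closed complex submanifold satisfies a stronger condition, due to Thom \cite{Thom}: it is induced from the Thom class $\theta\in H^{2q}(MU(q),\Z)$ by a map to the Thom space $MU(q)$.

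We show that both conditions are sufficient. A more precise statement is Theorem \ref{th:precise}.

\begin{theorem}\label{th:main}
For every Stein manifold $X$ of dimension $n$ and every $q\ge 1$, the following hold.
\begin{enumerate}[\rm (a)]
\item Every element of $MU^{2q}(X)$ is the class of a finite holomorphic map $W\to X$, where $W$ is a Stein manifold of pure dimension $n-q$.
\item A class in $H^{2q}(X,\Z)$ is analytic if and only if it lies in the image of $\mu$. It is then the class of an effective cycle.
\item A class in $H^{2q}(X,\Z)$ is the class of a closed complex submanifold if and only if it equals $\varphi^*\theta$ for a continuous map $\varphi:X\to MU(q)$.
\end{enumerate}
\end{theorem}

The manifolds in (a) and (c) may be disconnected or empty, and $X$ need not have finite topological type. In particular, the answers depend only on the homotopy type of $X$. Standard topology, recalled in Section \ref{sec:top}, gives the following consequences. We write $\beta$ for the integral Bockstein.

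\begin{corollary}\label{cor:main}
Let $c\in H^{2q}(X,\Z)$.
\begin{enumerate}[\rm (i)]
\item If $c$ is the pullback of an analytic class by a continuous map from $X$ to any complex manifold, then $c$ is analytic.
\item If $H^k(X,\Z)$ is torsion free for all odd $k\ge 2q+3$, then $c$ is analytic.
\item If $n\le 2q+4$, then $c$ is analytic if and only if $\beta Sq^2c=0$.
\item If $n\le 4q-1$ and $c$ is analytic, then $c$ is the class of a closed complex submanifold.
\end{enumerate}
\end{corollary}

\begin{example}
Consider a complex vector bundle on $X$ with $c_1=c_2=0$. Its classifying map lifts to the connective cover $BU\langle 6\rangle$, on which $c_3$ is twice a generator of $H^6$. The integral cohomology of $BU\langle 6\rangle$ is concentrated in even degrees (see \cite{AHS}), so this generator lifts to $MU^6$. Hence there is an analytic cycle $V$ in $X$ with $2[V]=c_3$.

The conditions in (b) and (c) are different. Let $X$ be homotopy equivalent to the $12$-skeleton of $BSU(3)$. Then $c_2$ is analytic. Modulo $2$ we have $Sq^2c_2=c_3$, and $c_3^2$ is not a multiple of $c_2$. On the other hand, $(Sq^2\theta)^2$ is a multiple of $\theta$ on $MU(2)$. So $c_2$ is not the class of a complex submanifold. Obstructions of this kind go back to Hartshorne, Rees, and Thomas \cite{HRT}.
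\qed
\end{example}

Let us compare Theorem \ref{th:main} with earlier work.

That every class of degree two is analytic is a classical consequence of Oka's solution of the second Cousin problem. By Grauert's Oka principle \cite{Grauert}, all Chern classes of topological complex vector bundles on $X$ are analytic. It follows that there is no obstruction with rational coefficients; see Cornalba and Griffiths \cite{CG}. Atiyah and Hirzebruch \cite{AH} showed that analytic classes are killed by all differentials of the spectral sequence for $K$-theory, and they found nonanalytic torsion classes on Stein manifolds. Buchstaber \cite{Buchstaber} compared these obstructions with the stronger ones given by complex cobordism. To our knowledge, no necessary and sufficient condition valid in all codimensions was known, either for cycles or for submanifolds. For the smoothing of algebraic cycles on projective manifolds, see Koll\'ar and Voisin \cite{KV}.

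Our method has a parallel in Forstneri\v c's parametric h-principle for immersions of open Riemann surfaces into the Riemann sphere \cite{FImm}. The difficulty there is a finite set of poles that moves with the parameter. Near each parameter value he chooses a contour which the poles do not cross, solves the problem inside it, and combines the solutions by a partition of unity in the parameter. His second tool is a parametric Mergelyan theorem for manifold valued maps.

Here the moving finite set is the fibre of $W\to X$. Our local solutions do not form a convex set, so in Section \ref{sec:germs} we use the partition of unity as barycentric coordinates in a classifying space, in the manner of Segal \cite{Segal73}. The outcome is an analytic relative of the description of algebraic cobordism by finite quasi-smooth schemes in \cite{EHKSY}, which we do not use. In Section \ref{sec:Mergelyan} we adapt the Mergelyan argument of \cite{FImm} to obtain universal examples. In Section \ref{sec:proof} we pull them back to $X$, using a recent theorem of An, Du, Guo, Wang, and Xie \cite{ADGWX}, which builds on \cite{OpenAI}.

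\section{Topological preliminaries}\label{sec:top}

Fix $m\ge 0$ and set $r=q+m$, so that $r>m$. Let $B$ be the Grassmannian of $r$-planes in some $\C^k$, and let $E\subset B\times\C^k$ be the tautological bundle. We identify $B$ with the zero section of $E$. The Thom space $T=E\cup\{\infty\}$ is a finite subcomplex of $MU(r)$, and it contains any given skeleton if $k$ is large. The \emph{zero set} of a map $G$ into $E$ or $T$ is $Z(G)=G^{-1}(B)$. Write $S^j=\R^j\cup\{\infty\}$, and let $\Omega^jT$ be the space of based maps $S^j\to T$.

Let $Y$ be a manifold or a compact polyhedron, and let $O\subset Y\times\R^j$ be open. We call a continuous map $G:O\to E$ \emph{admissible} if the projection $Z(G)\to Y$ is proper. Then $Z(G)$ is closed in $Y\times S^j$. Choose a continuous function $\kappa:Y\times S^j\to[1,\infty]$ which equals $1$ near $Z(G)$ and $\infty$ near the complement of $O$. The product $\kappa G$, taken to be $\infty$ where $\kappa=\infty$, is a continuous map $Y\times S^j\to T$. It defines a homotopy class
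\[
 \langle G\rangle\in[Y,\Omega^jT].
\]

The functions $1/\kappa$ form a convex set, so $\langle G\rangle$ depends only on the germ of $G$ along $Z(G)$. It is natural under pullback by continuous maps into $Y$, and hence invariant under admissible homotopies. If $G$ is the restriction to $f^{-1}(E)$ of a map $f:Y\times S^j\to T$ with $f(\cdot,\infty)=\infty$, then $\langle G\rangle=[f]$.

Suppose that $Y$ is a complex manifold, $\R^j=\C^m$, and $G$ is holomorphic and transverse to $B$. Then $Z(G)$ is a closed complex submanifold of $Y\times\C^m$ of codimension $r$, and $\langle G\rangle$ is its Pontryagin--Thom class. The image of $\langle G\rangle$ in $MU^{2q}(Y)$ is, by definition, the class of the projection $Z(G)\to Y$.

\begin{lemma}\label{lem:top}
\begin{enumerate}[\rm (a)]
\item If $n\le 4q+2m-1$, then the natural map $[X,\Omega^{2m}MU(r)]\to MU^{2q}(X)$ is surjective.
\item Every map $X\to\Omega^{2m}MU(r)$ is homotopic to a composition $X\to P\to\Omega^{2m}T$, where $P$ is a compact polyhedron and $k$ is large enough.
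\end{enumerate}
\end{lemma}

\begin{proof}
The manifold $X$ has the homotopy type of a CW complex of dimension at most $n$ \cite{AF}. The space $MU(r)$ is $(2r-1)$-connected, and $\Sigma^2MU(r)\to MU(r+1)$ is $(4r+3)$-connected. By the Freudenthal theorem, every stable class on a complex of dimension at most $4r-1$ is represented by a map to $MU(r)$. Applied to $X_+\wedge S^{2m}$, this gives (a).

By cellular approximation, a map $X_+\wedge S^{2m}\to MU(r)$ can be deformed into $T$ for large $k$. The space $\Omega^{2m}T$ is $(2q-1)$-connected, hence simply connected, and its homotopy groups are finitely generated. So it receives an $n$-connected map from a compact polyhedron $P$. Every map from $X$ lifts to $P$ up to homotopy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}, assuming Theorem \ref{th:main}]
Part (i) follows from the naturality of $\mu$, and (iv) from Lemma \ref{lem:top}(a) with $m=0$. The obstructions to lifting $c$ through the Postnikov tower of $MU$ lie in the groups $H^{2q+2i+1}(X,\pi_{2i}MU)$, $i\ge 1$. They are torsion elements, since the $k$-invariants of $MU$ have finite order. The groups $\pi_{2i}MU$ are free of finite rank, so (ii) follows. The first obstruction is $\beta Sq^2c$, and it is the only one if $n\le 2q+4$.
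\end{proof}

\section{A parametric h-principle for holomorphic germs\\ along finite sets}\label{sec:germs}

We denote points of $\C^m$ by $t$. For $0\le j\le 2m$, let $\R^j\subset\C^m=\R^{2m}$ be the subspace of the first $j$ real coordinates.

\begin{definition}\label{def:family}
A \emph{holomorphic $j$-family} over a compact polyhedron $P$ is a pair $(f,F)$ of the following kind. First, $f:P\times\R^j\to T$ is continuous and equals $\infty$ outside a compact set. Second, $F$ is the germ along $Z(f)$ of a continuous map $F:O\to E$, where $O$ is an open neighbourhood of $Z(f)$ in $P\times\C^m$, such that
\begin{enumerate}[\rm (i)]
\item $F=f$ on $O\cap(P\times\R^j)$, and
\item for each $p\in P$, the map $F(p,\cdot)$ sends every component of its domain holomorphically into a single fibre of $E$, and its zeros are isolated.
\end{enumerate}
\end{definition}

We also view $f$ as a map $P\to\Omega^jT$. The compact set $Z(f)$ has finite fibres over $P$. Holomorphic families can be pulled back by continuous maps of parameter spaces, and translated by continuous maps $P\to\R^j$. Families over the simplices of a triangulation which agree on common faces define a family over $P$.

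\begin{proposition}\label{prop:germs}
Let $0\le j\le 2m$. For every compact polyhedron $P$, every continuous map $P\to\Omega^jT$ is homotopic to the map $f$ of a holomorphic $j$-family $(f,F)$.
\end{proposition}

The proof is by induction on $j$. We begin with the initial case.

\begin{lemma}\label{lem:initial}
Proposition \ref{prop:germs} holds for $j=0$.
\end{lemma}

\begin{proof}
Consider the vector space of polynomial maps $Q:\C^m\to\C^r$ of degree at most $d$ with $Q(0)=0$. For distinct points $t_0,\ldots,t_d\in\C^m$, the equations $Q(t_0)=\cdots=Q(t_d)$ are $dr$ independent linear conditions, by Lagrange interpolation. Hence the maps with an infinite fibre lie in a $GL_r(\C)$-invariant algebraic subset of codimension at least
\[
 dr-(d+1)m=dq-m.
\]
The connectivity of the complement of this subset tends to infinity with $d$. For large $d$, the bundle associated with $E$ and having this complement as its fibre therefore admits a continuous section. This is a continuous family of polynomial maps $Q_b:\C^m\to E_b$ $(b\in B)$ with finite fibres and $Q_b(0)=0$. Given $f:P\to T$, set $F(p,t)=f(p)+Q_b(t)$ whenever $f(p)\in E_b$.
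\end{proof}

Now fix $j<2m$, and let $s$ be the last coordinate on $\R^{j+1}=\R^j\times\R$. We define a simplicial monoid $\Mscr$. Its $l$-simplices are the triples $(\ell,f,F)$, where $\ell:\Delta^l\to[0,\infty)$ is continuous, $(f,F)$ is a holomorphic $(j+1)$-family over $\Delta^l$, and $f=\infty$ outside the set $\{0<s<\ell(p)\}$.

The product of $(\ell,f,F)$ and $(\ell',f',F')$ has length $\ell+\ell'$. It is obtained by translating $(f',F')$ by $\ell(p)$ in the $s$-direction and placing it next to $(f,F)$. The two zero sets are disjoint and compact, so the two germs combine. The product is associative, and the triple with $\ell=0$ is a unit. Since a simplex retracts onto each of its horns, $\Mscr$ is a Kan complex.

\begin{lemma}\label{lem:connected}
The simplicial set $\Mscr$ is connected.
\end{lemma}

\begin{proof}
Let $(\ell,f,F)$ be a vertex, and let $t_0$ be one of the finitely many zeros of $f$. Choose a small closed ball $D\subset\C^m$ centred at $t_0$ on which $F$ is holomorphic, has values in one fibre $E_b$, and has no other zero. Let $D'\subset D$ be a smaller concentric open ball. As $m<r$, the set $F(D)$ has measure zero in $E_b$. So there is a vector $c\in E_b\setminus F(D)$ with $|c|<|F|$ on $D\setminus D'$.

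Choose a continuous function $\chi:D\to[0,1]$ which equals $1$ on $D'$ and vanishes near $bD$. For $0\le\tau\le1$, the zeros of $F-\tau\chi c$ form a compact analytic subset of $D'$, hence a finite set. For $\tau=1$ there are none. Modifying $f$ in the same way on $D\cap\R^{j+1}$ gives an edge of $\Mscr$ that removes the zero $t_0$.

When all zeros have been removed, the path $f/(1-\tau)$ leads to the constant map $\infty$. Finally, we shrink $\ell$ to $0$.
\end{proof}

The geometric realisation $|\Mscr|$ is thus a connected topological monoid (in compactly generated spaces). Its classifying space $\BM$ consists of the points $[\gamma_1|\cdots|\gamma_l;\lambda]$, with $\gamma_i\in|\Mscr|$ and $\lambda=(\lambda_0,\ldots,\lambda_l)\in\Delta^l$, subject to the usual identifications. By connectedness, the canonical map
\begin{equation}\label{eq:completion}
 |\Mscr|\longrightarrow\Omega\BM
\end{equation}
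is a weak homotopy equivalence; see \cite[Proposition 1.5]{Segal74} or \cite[Sect.\ 15]{May}.

Forgetting the germ $F$, we may regard a point $\gamma\in|\Mscr|$ as a loop $s\mapsto\gamma(s)$ in $\Omega^jT$, defined on $[0,\ell(\gamma)]$. Products correspond to concatenation of loops. Hence the formula
\[
 \sigma[\gamma_1|\cdots|\gamma_l;\lambda]
 =(\gamma_1\cdots\gamma_l)\Big(\sum_{i=1}^l\lambda_i\,\ell(\gamma_1\cdots\gamma_i)\Big)
\]
defines a based map $\sigma:\BM\to\Omega^jT$. The composition of \eqref{eq:completion} with $\Omega\sigma$ sends $\gamma$ to the same loop, rescaled to $[0,1]$.

\begin{lemma}\label{lem:walls}
For every holomorphic $j$-family $(f,F)$ over a compact polyhedron $P$ there is a map $\psi:P\to\BM$ such that $\sigma\circ\psi$ is homotopic to $f$.
\end{lemma}

\begin{proof}
Choose a representative $F:O\to E$ and a compact neighbourhood $C\subset O$ of $Z(f)$ in $P\times\R^{j+1}$. For small $\epsilon>0$, the compact set
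\[
 Z=Z(F)\cap C\cap\{|s|\le\epsilon\}
\]
lies in the interior of $C$, because its part in $\{s=0\}$ is $Z(f)$. The fibres of $Z$ over $P$ are finite.

Say that $a\in(-\epsilon,\epsilon)$ is \emph{free} over a subset $P_0\subset P$ if $Z$ misses the wall $P_0\times\R^j\times\{a\}$. All but finitely many numbers are free over a given point. A number that is free over a point is free over a neighbourhood of it. Hence there are a triangulation of $P$ and, for every vertex $v$, a number $a_v$ which is free over the closed star of $v$. After a small perturbation, the numbers $a_v$ are distinct. We use them to order the vertices.

Choose a continuous function $\kappa:P\times\R^j\times[-\epsilon,\epsilon]\to[1,\infty]$ that equals $1$ near $Z$, and equals $\infty$ on the chosen walls and outside a compact subset of the interior of $C$. Then $f'=\kappa F$ is a continuous map to $T$. Its zero set is $Z$, it agrees with $F$ near $Z$, and it equals $\infty$ on the walls.

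Over a simplex with vertices $v_0<\cdots<v_l$, cut $(f',F)$ along the walls $s=a_{v_0},\ldots,s=a_{v_l}$. After translation, the piece between $a_{v_{i-1}}$ and $a_{v_i}$ is an $l$-simplex of $\Mscr$ of constant length $a_{v_i}-a_{v_{i-1}}$. Let $\gamma_i:\Delta^l\to|\Mscr|$ be its characteristic map. For a point $p$ with barycentric coordinates $\lambda$, put
\[
 \psi(p)=[\gamma_1(p)|\cdots|\gamma_l(p);\lambda].
\]
Removing a vertex either deletes the first or the last piece, or joins two adjacent pieces. These are the face relations in $\BM$, so $\psi$ is well defined and continuous on $P$.

By construction, $\sigma\psi(p)=f'(p,\cdot,a(p))$, where $a(p)=\sum_i\lambda_ia_{v_i}$. Deforming $a(p)$ linearly to $0$ gives a homotopy from $\sigma\circ\psi$ to $f'|_{s=0}$. The latter map has the same zero set as $f$ and agrees with $f$ near it, so it is homotopic to $f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:germs}]
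Assume the statement for some $j<2m$ and all compact polyhedra. A map $\varphi:P\to\Omega^{j+1}T$ is adjoint to a based map $\varphi':P'\to\Omega^jT$, where
\[
 P'=(P\times[0,1])/(P\times\{0,1\}).
\]
The induction hypothesis for $P'$ and Lemma \ref{lem:walls} give $\psi:P'\to\BM$ with $\sigma\circ\psi\simeq\varphi'$. Since $\BM$ is connected, we may assume that $\psi$ is based. Since $\Omega^jT$ is simply connected, the homotopy may be taken to be based as well.

By \eqref{eq:completion}, the adjoint $P\to\Omega\BM$ of $\psi$ factors up to homotopy through a map $P\to|\Mscr|$. As $\Mscr$ is a Kan complex, we may assume that this map is simplicial for a triangulation of $P$. It then defines a holomorphic $(j+1)$-family $(f,F)$ over $P$. Up to a rescaling of the variable $s$, the map $f$ is the adjoint of a based map homotopic to $\sigma\circ\psi$. Hence $f\simeq\varphi$.
\end{proof}

\section{Parametric Mergelyan approximation\\ with algebraic zero set}\label{sec:Mergelyan}

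Next, we make a holomorphic $2m$-family depend holomorphically on the parameter. At the same time, we confine its zeros to an algebraic hypersurface in the parameter space. The first step of the proof follows the argument for functions in \cite[Theorem 4.1]{FImm}.

\begin{proposition}\label{prop:Mergelyan}
Let $(f,F)$ be a holomorphic $2m$-family over a compact polyhedron $P\subset\R^N\subset\C^N$. There are an open neighbourhood $U\subset\C^N$ of $P$, a nonzero polynomial $\phi$ on $\C^N$, an open set $O\subset U\times\C^m$, and a holomorphic map $G:O\to E$, admissible over $U$, such that
\begin{enumerate}[\rm (a)]
\item $G$ is transverse to $B$,
\item the restriction of $\langle G\rangle$ to $P$ is $[f]$, and
\item $\phi(z)=0$ for every $(z,t)\in Z(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z=Z(f)$, and denote its fibre over $p$ by $Z_p$. On a neighbourhood $O_0$ of $Z$ in $P\times\C^m$, we describe $f$ by two maps $e$ and $v$. Here $e(p,t)$ is the orthogonal projection of $\C^k$ onto the $r$-plane over which $f(p,t)$ lies, and $v(p,t)\in\C^k$ is the vector part of $f(p,t)$. Both maps are continuous, and both are holomorphic in $t$, since $e$ is locally constant in $t$.

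\smallskip\noindent\emph{1) Polynomial approximation.}
For $p_0\in P$, let $D$ be a union of small closed balls centred at the points of $Z_{p_0}$. We choose them so that $\{p_0\}\times D\subset O_0$ and some linear function maps them onto pairwise disjoint discs. Then $D$ is polynomially convex. For $p$ near $p_0$ we have $Z_p\subset\mathring D$ and $\{p\}\times D\subset O_0$.

In this way we get finitely many compact sets $P_i\subset P$, whose interiors cover $P$, and polynomially convex compact sets $D_i$, such that $P_i\times D_i\subset O_0$ and $Z_p\subset\mathring D_i$ for $p\in P_i$. The set
\[
 O_1=\{(p,t)\in P\times\C^m: t\in\mathring D_i\text{ whenever }p\in P_i\}
\]
is a bounded open neighbourhood of $Z$.

Let $h$ be an entry of $e$ or $v$. Take a fine partition of unity $\{\chi_\nu\}$ on $P$, with the support of $\chi_\nu$ in some $P_{i(\nu)}$, and a point $p_\nu$ in each support. Approximate $h(p_\nu,\cdot)$ on $D_{i(\nu)}$ by a polynomial $h_\nu$. By the uniform continuity of $h$ on the sets $P_i\times D_i$, the sum $\sum_\nu\chi_\nu(p)h_\nu(t)$ approximates $h$ uniformly on $O_1$. By the Weierstrass theorem, we can replace each $\chi_\nu$ by a polynomial.

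Thus there are a $k\times k$ matrix $A(z,t)$ and a vector $u(z,t)$, with entries in $\C[z,t]$, which approximate $e$ and $v$ on $O_1$ as closely as we wish.

\smallskip\noindent\emph{2) Retraction to $E$.}
Let $\Nscr$ be the open set of $k\times k$ matrices having no eigenvalue on the circle $|\zeta-1|=1/2$ and exactly $r$ eigenvalues inside it. For $A\in\Nscr$, put
\[
 \Pi(A)=\frac1{2\pi i}\int_{|\zeta-1|=1/2}(\zeta I-A)^{-1}d\zeta,
 \qquad R(A,u)=\big(\operatorname{im}\Pi(A),\,\Pi(A)u\big).
\]
The matrix $\Pi(A)$ is an idempotent of rank $r$, the map $R:\Nscr\times\C^k\to E$ is holomorphic, and $R(e,v)=f$.

Fix compact neighbourhoods $C_0\subset\mathring C$ and $C\subset O_1$ of $Z$ in $P\times\C^m$. If the approximation in step 1 is close enough, then the maps
\[
 G_\tau=R\big((1-\tau)e+\tau A,\ (1-\tau)v+\tau u\big),\qquad 0\le\tau\le1,
\]
are defined on $C$ and have no zeros on $\overline{C\setminus C_0}$. Choose a bounded open neighbourhood $O_2$ of $C_0$ in $\C^N\times\C^m$ such that $A(\overline{O}_2)\subset\Nscr$ and $\overline{O}_2\cap(P\times\C^m)\subset C$.

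The map $u\mapsto R(A,u)$ is linear and onto a fibre of $E$. By Sard's theorem, after adding a small generic constant vector to $u$, the map $G=R(A,u)$ is transverse to $B$ on $O_2$. This change preserves the stated properties of $G_\tau$.

Now $G$ has no zeros on the part of $bO_2$ over $P$. By compactness, the same holds over a neighbourhood $U$ of $P$. Therefore $G$ is admissible on $O=O_2\cap(U\times\C^m)$. It satisfies (a), and the admissible homotopy $G_\tau$ gives (b).

\smallskip\noindent\emph{3) The polynomial $\phi$.}
The manifold $Z(G)$ is empty or has pure dimension $N+m-r=N-q$. Consider the algebraic set
\[
 \Gamma=\{(z,t,e'): (e')^2=e',\ \ e'A(z,t)=A(z,t)e',\ \ e'u(z,t)=0\},
\]
where $e'$ is a $k\times k$ matrix. It contains the graph of $\Pi(A)$ over $Z(G)$. We claim that this graph is open in $\Gamma$.

At a nearby point of $\Gamma$, the idempotent $e'$ commutes with $A$, and hence with $\Pi=\Pi(A)$. It follows that $(e'-\Pi)^3=e'-\Pi$. Since $\|e'-\Pi\|<1$, we get $e'=\Pi$. Then $\Pi u=0$, so $(z,t)\in Z(G)$. This proves the claim.

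The graph is therefore contained in the union of the $(N-q)$-dimensional irreducible components of $\Gamma$. The projection of this union to $\C^N$ lies in an algebraic set of dimension at most $N-q<N$. This gives (c).
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We shall prove the following Oka principle for submanifolds.

\begin{theorem}\label{th:precise}
Let $X$ be a Stein manifold, $q\ge1$, and $m\ge0$. Every element of $[X,\Omega^{2m}MU(q+m)]$ is the Pontryagin--Thom class of a closed complex submanifold $W\subset X\times\C^m$ of codimension $q+m$ whose projection to $X$ is proper.
\end{theorem}

Theorem \ref{th:main} follows from it. The manifold $W$ is Stein, and its projection $g:W\to X$ is finite, since the fibres are compact analytic subsets of $\C^m$. For large $m$, Lemma \ref{lem:top}(a) thus gives part (a). Part (b) follows from (a), the identity $\mu[g]=[g_*W]$, and the necessary condition recalled in Section 1. Part (c) is the case $m=0$.

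We use two results on Oka manifolds.
\begin{enumerate}[\rm (A)]
\item Let $X$ be Stein and $Y$ be Oka. Every continuous map $X\to Y$ is homotopic to a holomorphic one \cite[Theorem 5.4.4]{FBook}. For every holomorphic map $h:X\to Y$ there is a holomorphic map $H:X\times\C^l\to Y$ such that $H(\cdot,0)=h$ and $H(x,\cdot)$ is a submersion at $0$ for all $x\in X$ \cite[Theorem 1.3]{Kusakabe}.
\item If $Y$ is a connected complex manifold, $\Sigma\subset Y$ is a proper closed analytic subset, and $Y\setminus\Sigma$ is Oka, then $Y$ is Oka \cite[Theorem 1.9]{ADGWX}.
\end{enumerate}
The following consequence of (A) is standard.

\begin{lemma}\label{lem:transverse}
Let $X$ be Stein, let $Y$ be Oka, and let $g:W'\to Y$ be a proper holomorphic map from a complex manifold. Then every continuous map $X\to Y$ is homotopic to a holomorphic map transverse to $g$.
\end{lemma}

\begin{proof}
Choose a holomorphic map $h_0$ in the given homotopy class, and exhaust $X$ by compact sets $K_i\subset\mathring K_{i+1}$. Given $h_{i-1}$, take a map $H_i$ as in (A) with $H_i(\cdot,0)=h_{i-1}$. It is a submersion near $K_i\times\{0\}$. By Sard's theorem, there are arbitrarily small $\zeta_i$ such that $h_i=H_i(\cdot,\zeta_i)$ is transverse to $g$ on $K_i$. As $g$ is proper, this property persists under holomorphic perturbations that are small on $K_{i+1}$.

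If each $\zeta_i$ is chosen small enough, then $h_i$ converges locally uniformly to a holomorphic map $h$ transverse to $g$. Moreover, the homotopies $H_i(\cdot,\tau\zeta_i)$, $0\le\tau\le1$, concatenate to a homotopy from $h_0$ to $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:precise}]
By Lemma \ref{lem:top}(b) and Proposition \ref{prop:germs}, the given element is represented by $f\circ\rho$, where $\rho:X\to P$ is a continuous map to a compact polyhedron and $(f,F)$ is a holomorphic $2m$-family over $P$. Embed $P$ in some $\R^N$, and let $U$, $\phi$, and $G:O\to E$ be given by Proposition \ref{prop:Mergelyan}.

The map $\rho$ need not be homotopic to a holomorphic map into $U$. We therefore enlarge $U\times\C$ to an Oka manifold over which $G$ remains admissible. Consider the affine hypersurface
\[
 \widetilde Y=\{(z,\xi,\eta)\in\C^N\times\C^2:\ \xi\,\phi(z)=\eta(1-\eta)\}
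\]
and its disjoint closed subvarieties $\Sigma_i=\{\phi=0,\ \eta=i\}$, $i=0,1$. The map
\[
 \iota(z,w)=\big(z,\ w(1-w\phi(z)),\ w\phi(z)\big)
\]
is a biholomorphism of $\C^N\times\C$ onto $\widetilde Y\setminus\Sigma_1$. Its inverse is given by $w=\eta/\phi(z)$ where $\phi(z)\ne0$, and by $w=\xi/(1-\eta)$ where $\eta\ne1$. The involution $\eta\mapsto1-\eta$ shows that $\widetilde Y\setminus\Sigma_0$ is also biholomorphic to $\C^{N+1}$. In particular, $\widetilde Y$ is smooth.

Put
\[
 Y=\iota(U\times\C)\cup(\widetilde Y\setminus\Sigma_0),\qquad \Sigma=Y\cap\Sigma_0.
\]
Then $Y$ is open in $\widetilde Y$, and $\Sigma$ is a closed analytic subset of $Y$ contained in $\iota(U\times\C)$. Since $\phi\not\equiv0$, the set $Y\setminus\Sigma\cong\C^{N+1}$ is dense in $Y$. Hence $Y$ is connected, and it is an Oka manifold by (B).

Define a holomorphic map $G'$ on an open subset of $Y\times\C^m$ by
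\[
 G'(\iota(z,w),t)=G(z,t),\qquad (z,t)\in O,\ w\in\C.
\]
It is transverse to $B$, and its zero set $W'\cong Z(G)\times\C$ is proper over $\iota(U\times\C)$. By Proposition \ref{prop:Mergelyan}(c), the projection of $W'$ is contained in $\Sigma$. As $\Sigma$ is closed in $Y$ and lies in $\iota(U\times\C)$, the projection $g:W'\to Y$ is proper. Thus $G'$ is admissible over $Y$. By Proposition \ref{prop:Mergelyan}(b), the map $x\mapsto\iota(\rho(x),0)$ pulls $\langle G'\rangle$ back to $[f\circ\rho]$.

By Lemma \ref{lem:transverse}, this map is homotopic in $Y$ to a holomorphic map $h:X\to Y$ transverse to $g$. Then $G''(x,t)=G'(h(x),t)$ is holomorphic, admissible over $X$, and transverse to $B$. Its zero set $W$ is a closed complex submanifold of $X\times\C^m$ of codimension $q+m$, and it is proper over $X$. The Pontryagin--Thom class of $W$ is
\[
 \langle G''\rangle=h^*\langle G'\rangle=[f\circ\rho],
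\]
as required.
\end{proof}

\end{document}
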